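\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\title[Characterization of the Regular Free Boundary]{The Variable Coefficient Thin Obstacle Problem: Characterization of the Regular Free Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

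\begin{abstract}
We determine which sets occur as regular free boundaries in the Signorini problem with a rough metric in $n+1$ dimensions. For $W^{1,p}$ metrics with $p\in(n+1,\infty]$ they are exactly the hypersurfaces of Besov class $B^{2-2/p}_{p,p}$. For $C^{0,\alpha}$ metrics they are exactly the $C^{1,\alpha}$ hypersurfaces, and for continuous or VMO metrics they are exactly the boundaries of vanishing Reifenberg flat sets. The critical exponent $p=n+1$ is settled as well.

We further show that Dini continuity of the metric is the precise threshold both for the $C^1$ regularity of the regular free boundary and for the $3/2$-growth of solutions. For $C^{1,\alpha}$ obstacles with $\alpha\in(1/2,1)$ the regular free boundaries are exactly the $C^{1,\alpha-1/2}$ hypersurfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the variable coefficient \emph{thin obstacle} or \emph{Signorini problem}. Koch, R\"uland and Shi \cite{KRS17a} proved that for a metric of class $W^{1,p}$, $p>n+1$, the regular part of the free boundary is a $C^{1,\alpha}$ hypersurface for some $\alpha>0$. Our aim is to replace this statement by necessary and sufficient conditions, and to extend it to metrics which have only vanishing mean oscillation (VMO).

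We first describe the set-up. Let $n\geq2$, let $B_1^+=B_1\cap\{x_{n+1}>0\}\subset\R^{n+1}$ and $B_1'=B_1\cap\{x_{n+1}=0\}$. We identify $\{x_{n+1}=0\}$ with $\R^n$. A \emph{metric} is a measurable field $A=(a^{ij})$ of symmetric matrices with eigenvalues in $[\lambda,\lambda^{-1}]$, where $\lambda\in(0,1)$. A \emph{solution} is a function $w\in H^1(B_1^+)$ with $w\geq0$ on $B_1'$ and
\begin{equation}\label{eq:vi}
\int_{B_1^+}A\nabla w\cdot\nabla(v-w)\,dx\geq0
\end{equation}
for all $v\in H^1(B_1^+)$ such that $v\geq0$ on $B_1'$ and $v=w$ near $\p B_1$. This is the weak form of
\begin{align*}
\p_i a^{ij}\p_jw&=0\ \text{ in }B_1^+,\\
w\geq0,\quad a^{n+1,j}\p_jw\leq0,\quad w\,a^{n+1,j}\p_jw&=0\ \text{ on }B_1'.
\end{align*}
The \emph{contact set} is $\Lambda_w=\{x\in B_1'|\ w(x)=0\}$, and the \emph{free boundary} $\Gamma_w$ is its boundary in $B_1'$. We define the \emph{vanishing order} at $x\in\Gamma_w$ and the \emph{regular free boundary} by
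\[
\kappa_x=\liminf_{r\to0}\frac{\ln\sup_{B_r^+(x)}|w|}{\ln r},\qquad \Gamma_{3/2}(w)=\{x\in\Gamma_w|\ \kappa_x<2\}.
\]
For VMO metrics we will see that $\Gamma_{3/2}(w)$ is relatively open in $\Gamma_w$ and that $w$ vanishes to order exactly $3/2$ at its points. So this is the regular free boundary of \cite{KRS17a}.

\subsection{Main results}

We measure flatness by a two-sided version of Jones' $\beta$-numbers. For a closed set $\Lambda\subset\R^n$, let $\beta(x,r)=\beta_\Lambda(x,r)$ be the least $\delta\geq0$ for which there is an affine function $\ell$ with $|\nabla\ell|=1$ and
\begin{equation}\label{eq:beta}
\ell\leq\delta r\ \text{ on }B_r'(x)\cap\Lambda,\qquad \ell\geq-\delta r\ \text{ on }B_r'(x)\setminus\Lambda.
\end{equation}
We call $\Lambda$ \emph{vanishing Reifenberg flat} near a point if $\beta(x,r)\to0$ as $r\to0$, uniformly for $x$ near that point. We write $x=(x'',x_n)$ for $x\in\R^n$.

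\begin{thm}[Characterization]\label{thm:main}
Let $\Lambda\subset\R^n$ be closed with $0\in\p\Lambda$. Consider the following classes of metrics and conditions on $\Lambda$ near the origin.
\begin{itemize}
\item[(i)] $A\in W^{1,p}$, $p\in(n+1,\infty]$: after a rotation, $\Lambda=\{x_n\leq g(x'')\}$ with $g\in B^{2-2/p}_{p,p}(\R^{n-1})$.
\item[(ii)] $A\in C^{0,\alpha}$, $\alpha\in(0,1)$: after a rotation, $\Lambda=\{x_n\leq g(x'')\}$ with $g\in C^{1,\alpha}(\R^{n-1})$.
\item[(iii)] $A\in W^{1,n+1}$: for some $r_0>0$,
\[
\int_0^{r_0}\int_{B'_{r_0}}\Big(\frac{\beta(x,r)}{r}\Big)^{n+1}dx\,dr<\infty .
\]
\item[(iv)] $A\in C^0$, or $A\in\mathrm{VMO}$: $\Lambda$ is vanishing Reifenberg flat.
\end{itemize}
In each case the condition holds if and only if there are a half-ball $B_R^+$, a metric of the given class and a solution $w$ in $B_R^+$ with $\Lambda_w=\Lambda\cap B_R'$ and $0\in\Gamma_{3/2}(w)$.
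\end{thm}

For finite $p$ the space in (i) is $W^{2-2/p,p}(\R^{n-1})$, a proper subspace of $C^{1,1-\frac{n+1}{p}}$. For $p=\infty$ it is the Zygmund class, in which $|\nabla g(x+h)+\nabla g(x-h)-2\nabla g(x)|\leq C|h|$. In particular, Lipschitz metrics give a log-Lipschitz normal, but not $C^{1,1}$ regularity. The range of $p$ cannot be enlarged: for $p=n+1$ the regular free boundary may have no tangent plane, and for $p<n+1$ it need not be vanishing Reifenberg flat (Example \ref{ex:spiral}).

The second result locates the threshold for $C^1$ regularity and for optimal growth.

\begin{thm}[The Dini threshold]\label{thm:dini}
Let $\mu$ be a concave modulus of continuity.
\begin{itemize}
\item[(i)] Let $\int_0^1\mu(t)\frac{dt}{t}<\infty$, and let $w$ be a solution for a metric with modulus of continuity $\mu$. Then $\Gamma_{3/2}(w)$ is a $C^1$ hypersurface, and with $C=C(n,\lambda,\mu)$,
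\begin{equation}\label{eq:growth}
\sup_{B_r^+(x)}|w|\leq Cr^{3/2}\|w\|_{L^2(B_1^+)}\quad\text{for }x\in\Gamma_w\cap B_{1/2}',\ r\leq1/4.
\end{equation}
\item[(ii)] If the integral diverges, each of these two conclusions fails for some metric with modulus of continuity $\mu$.
\end{itemize}
\end{thm}

Finally, we consider a non-flat obstacle $\varphi$, that is, the constraints $w,v\geq\varphi$ on $B_1'$ in \eqref{eq:vi}. The contact set is then $\{w=\varphi\}$. Let $A\in C^{0,\alpha}$ and $\varphi\in C^{1,\alpha}$ with $\alpha\in(1/2,1)$. At a free boundary point $x$, let $L_x$ be the affine function which is tangent to $\varphi$ at $x$ on $\R^n$ and satisfies $A(x)\nabla L_x\cdot e_{n+1}=0$. In the spirit of \cite{RS17}, we call $x$ \emph{regular} if the vanishing order of $w-L_x$ at $x$ is less than $1+\alpha$.

\begin{thm}[Non-flat obstacles]\label{thm:obst}
Let $\alpha\in(1/2,1)$, $A\in C^{0,\alpha}$ and $\varphi\in C^{1,\alpha}$. Near each regular point the contact set is, after a rotation, the subgraph of a $C^{1,\alpha-1/2}$ function. Conversely, every such subgraph is locally the contact set near a regular point for $A=I$ and some $C^{1,\alpha}$ obstacle.
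\end{thm}

\subsection{Literature and context}

For the Laplacian, the optimal $C^{1,1/2}$ regularity of solutions is due to Athanasopoulos and Caffarelli \cite{AC06}, and the regularity of the regular free boundary to Athanasopoulos, Caffarelli and Salsa \cite{ACS08}. Lipschitz metrics were treated in \cite{GSVG14}, \cite{GPSVG16}, and $W^{1,p}$ metrics in \cite{KRS17a}.

The closest earlier results are the following.
\begin{itemize}
\item For $W^{1,p}$ metrics, Koch, R\"uland and Shi \cite{KRS17b} improved their theorem to $C^{1,1-\frac{n+1}{p}}$ regularity for $n+1<p<\infty$, and to $C^{1,\gamma}$ regularity for all $\gamma<1$ if $p=\infty$. These exponents are sharp on the H\"older scale. They also treated $C^{k,\alpha}$ metrics with $k\geq1$. For inhomogeneities they obtained a gain of three halves of a derivative and conjectured that it is optimal. Theorem \ref{thm:obst} establishes the corresponding gain, and its optimality, for $C^{1,\alpha}$ obstacles.
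\item For $C^{0,\alpha}$ metrics and $C^{1,\alpha}$ obstacles, R\"uland and Shi \cite{RS17} proved optimal regularity of solutions for $\alpha\neq1/2$. For $\alpha>1/2$ they showed that the regular free boundary is $C^{1,\gamma}$ for some $\gamma>0$, and they remarked that this restriction can be relaxed in the boundary problem.
\item For the zero obstacle and every $\alpha>0$, Jeon, Petrosyan and Smit Vega Garcia \cite{JPS} proved $3/2$-growth and $C^{1,\gamma}$ regularity for some $\gamma>0$. Their results hold even for almost minimizers.
\end{itemize}
We are not aware of earlier results on the regular free boundary below H\"older continuity of the metric, or of converse statements. For the classical obstacle problem, the role of the Dini condition and spiralling free boundaries were found by Blank \cite{Bl01}, and vanishing Reifenberg flatness for VMO coefficients by Blank and Hao \cite{BH15}. We do not treat interior obstacles or the non-regular part of the free boundary; for the latter see \cite{JPS}, \cite{AFS}.

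\subsection{Difficulties and strategy}

To reach the exact regularity class we need an estimate for the flatness which is \emph{linear} in the oscillation of the metric and which loses nothing in the decay rate. We freeze the coefficients, as in \cite{JPS}, and linearize around the $3/2$-homogeneous solutions, as in \cite{An16}, \cite{RS17}. Here the linearization is carried out with the maximum principle and has an explicit superlinear error (Lemma \ref{lem:lin}). Together with the expansions of De Silva and Savin \cite{DSS15}, this gives every decay exponent below one. The explicit error also gives access to the Lipschitz endpoint. Since solutions for VMO metrics need not be $C^1$, the stability of the contact set requires a separate iteration (Lemma \ref{lem:contact}).

For the converse statements we glue model solutions on a Whitney covering, as is done for barriers in \cite{KRS17a}. We also glue their conjugate potentials. This produces an exactly divergence free flux, from which the metric is read off. Prescribing a solution together with its conjugate is an idea used in the plane by David and Mayboroda \cite{DM21}.

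\subsection{Organization of the paper}

Section \ref{sec:prelim} fixes the notation and collects auxiliary results. The necessity part of Theorem \ref{thm:main} is proved in Section \ref{sec:fb}, and the sufficiency part in Section \ref{sec:converse}. Sections \ref{sec:opt} and \ref{sec:pert} contain the proofs of Theorems \ref{thm:dini} and \ref{thm:obst}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $x=(x',x_{n+1})=(x'',x_n,x_{n+1})$ and $e=e_{n+1}$. Balls in $\R^{n-1}$ are denoted by $B_r''$. Complex powers are taken with argument in $[0,\pi]$. We set
\[
w_s(x)=\Ree(x_n+i|x_{n+1}|)^s\quad(s=\tfrac12,\tfrac32),\qquad S_t=\{x_n\leq t,\ x_{n+1}=0\}.
\]
The symbol $\bar A$ always denotes a constant metric. We write $a\sim b$ if $C^{-1}b\leq a\leq Cb$.

In order to include obstacles, we study the more general inequality
\begin{equation}\label{eq:viF}
\int_{B_1^+}(A\nabla w+F)\cdot\nabla(v-w)\,dx\geq0,
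\end{equation}
with the same constraints as in \eqref{eq:vi}. Unless stated otherwise we assume that
\[
A\in\mathrm{VMO},\qquad F\cdot e=0\text{ on }B_1',\qquad K:=[F]_{C^{0,1/2+\sigma}(B_1^+)}<\infty
\]
for some $\sigma\in(0,1/2]$. In Theorems \ref{thm:main} and \ref{thm:dini} we have $F=0$ and take $\sigma=1/2$. Continuous metrics and $W^{1,n+1}$ metrics belong to VMO.

Subtracting the tangential vector $F(0)$ from $F$ does not change \eqref{eq:viF}, so we may assume $|F|\leq K$. For $x\in B_1'$ and $m>0$, the function $w(x+r\,\cdot)/m$ solves a problem of the same type, with $K$ replaced by $Kr^{3/2+\sigma}/m$.

\subsection{Auxiliary results}

\begin{lem}\label{lem:basic}
There is $\delta=\delta(n,\lambda)>0$ such that solutions of \eqref{eq:viF} satisfy
\[
\sup_{B_{3/4}^+}|w|+\|\nabla w\|_{L^{2+\delta}(B_{3/4}^+)}\leq C(\|w\|_{L^2(B_1^+)}+K).
\]
\end{lem}

\begin{proof}
Let $0\leq\eta\leq1$ be a cut-off function. For $k\geq0$ the functions $w\mp\eta^2(\pm w-k)_+$ are admissible, so De Giorgi's iteration gives the first bound. If $c\geq0$ is the mean of $w$ over $B_{2r}'(x)$, then $w-\eta^2(w-c)$ is admissible. The resulting Caccioppoli inequality and the Sobolev--Poincar\'e inequality give a weak reverse H\"older inequality for $\nabla w$ on half-balls. The same holds on interior balls, and Gehring's lemma \cite[Chapter V]{Gi83} gives the second bound.
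\end{proof}

We fix $q=q(n,\lambda)\in(n+1,\infty)$ with $\frac1q+\frac1{2+\delta}\leq\frac12$. For $x\in B_1'$ let $A_{x,r}$ be the mean of $A$ over $B_r^+(x)$, and put
\[
\omega(x,r)=\Big(\fint_{B_r^+(x)}|A-A_{x,r}|^q\Big)^{1/q},\qquad \omega^*(x,r)=\sup_{y\in B_1',\ B_t(y)\subset B_r(x)}\omega(y,t).
\]
We abbreviate $\omega^*=\omega^*(0,1)$. As $A$ is bounded and in VMO, $\omega^*(x,r)\to0$ uniformly as $r\to0$. If $B_t(y)\subset B_r(x)$, then
\begin{equation}\label{eq:means}
|A_{y,t}-A_{x,r}|+\omega(y,t)\leq C(r/t)^{n+1}\omega(x,r).
\end{equation}

\subsubsection*{Model solutions}
Let $\ell$ be a non-constant affine function on $\R^n$. Let $\tau$ be the root with positive imaginary part of $\bar A(\nabla\ell+\tau e)\cdot(\nabla\ell+\tau e)=0$. It is smooth in $(\bar A,\nabla\ell)$ and homogeneous of degree one in $\nabla\ell$, and $\Imm\tau\sim|\nabla\ell|$. We set
\[
U_{\bar A,\ell}(x)=\Ree\big(\ell(x')+\tau x_{n+1}\big)^{3/2}.
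\]
Its trace on $\R^n$ is $\ell_+^{3/2}$, and $U_{I,x_n}=w_{3/2}$. If $|\nabla\ell|\sim1$ and $|\ell(0)|\leq C$, then $U_{\bar A,\ell}$ is bounded in $C^{1,1/2}(B_1^+)$, and it depends on $(\bar A,\ell)$ in a Lipschitz way in the supremum norm.

Let $T$ be an affine map which preserves $\R^{n+1}_+$ and whose linear part $T_0$ satisfies $T_0T_0^t=c\bar A$ for some $c>0$. Composition with $T$ turns the problem for $\bar A$ into the problem for $I$, and $U_{\bar A,\ell}\circ T=U_{I,\ell\circ T}$. Given $x_*\in\{\ell=0\}$, we can choose $T$ such that
\begin{equation}\label{eq:T}
T(0)=x_*,\qquad U_{\bar A,\ell}\circ T=w_{3/2}.
\end{equation}
If $|\nabla\ell|\sim1$, then $T_0$ and $T_0^{-1}$ are bounded. In particular, $U_{\bar A,\ell}$ is a solution for $\bar A$.

\subsubsection*{Constant coefficients}
We use three known facts. The first two concern a solution $h$ of \eqref{eq:vi} for a constant metric $\bar A$; see \cite{AC06}, \cite{ACS08} and \cite[Chapter 9]{PSU}.
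\begin{itemize}
\item[(K1)] For $r<1$ we have $\|h\|_{C^{1,1/2}(B_r^+)}\leq C(r)\|h\|_{L^2(B_1^+)}$, and the Signorini conditions hold pointwise.
\item[(K2)] Let $h(0)=|\nabla h(0)|=0$. Then either $\sup_{B_r^+}|h|\leq Cr^2\sup_{B_1^+}|h|$ for all $r\leq1$, with $C=C(n,\lambda)$, or there are $r_j\to0$ and a linear function $\ell\neq0$ such that $h(r_j\,\cdot)/\sup_{B_{r_j}^+}|h|\to U_{\bar A,\ell}$ uniformly in $B_1^+$. (This is the gap $(3/2,2)$ for Almgren's frequency.)
\end{itemize}
A continuous function \emph{solves the linear problem} in a ball if it is even in $x_{n+1}$, vanishes on $S_0$ and is harmonic off $S_0$. The third fact is \cite[Theorem 4.5]{DSS15}.
\begin{itemize}
\item[(K3)] Let $v$ solve the linear problem in $B_1$, let $|v|\leq1$ and $k\geq0$. There is a polynomial $P$ of degree at most $k$ in $x'$ and $|x_n+ix_{n+1}|$ such that $w_{1/2}P$ is harmonic off $S_0$ and
\[
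|v-w_{1/2}P|\leq C(n,k)|x|^{k+1}w_{1/2}\quad\text{in }B_{1/2}.
\]
\end{itemize}
This estimate shows that $P$ is unique, depends linearly on $v$ and has bounded coefficients. For $k=1$ we have
\begin{equation}\label{eq:first}
w_{1/2}P=(b_0+b''\cdot x'')w_{1/2}+b_nw_{3/2},
\end{equation}
because $w_{3/2}=(2x_n-|x_n+ix_{n+1}|)w_{1/2}$ is harmonic and $x_nw_{1/2}$ is not.

\subsubsection*{Flat sets}
Let $\Lambda\subset\R^n$ be closed, let $0\in\Gamma:=\p\Lambda$, and let $\rho$ be the signed distance to $\Gamma$, positive outside $\Lambda$. We have $\beta(x,r)=0$ if $B_r'(x)\cap\Gamma=\emptyset$, and
\begin{equation}\label{eq:mono}
r\beta(x,r)\leq t\beta(y,t)\quad\text{if }B_r'(x)\subset B_t'(y).
\end{equation}

\begin{lem}\label{lem:geom}
\begin{itemize}
\item[(a)] Let $x\in\Gamma$, and let $\ell$ satisfy \eqref{eq:beta} with $\delta\leq1/10$. Then $|\rho-\ell|\leq\delta r$ on $B_{r/4}'(x)$.
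\item[(b)] Let $\beta(x,2^{-k})\leq b_k$ for $x\in\Gamma$ near $0$ and large $k$, where $\sum b_k<\infty$. Then near $0$, after a rotation, $\Lambda=\{x_n\leq g(x'')\}$ with $g\in C^1$. The outer normal $\nu$ satisfies $|\nu(x)-\nu(y)|\leq C\sum_{2^{-k}\leq C|x-y|}b_k$.
\item[(c)] Let $\Lambda=\{x_n\leq g(x'')\}$ near $0$ with $g$ Lipschitz, and let $n+1<p<\infty$. Then $g\in B^{2-2/p}_{p,p}$ near $0$ if and only if, for some $r_0>0$,
\begin{equation}\label{eq:Lp}
\int_0^{r_0}\int_{B_{r_0}'}\Big(\frac{\beta(x,r)}{r}\Big)^p dx\,dr<\infty.
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
(a) In $B_r'(x)$ the set $\Lambda$ lies between the half-spaces $\{\ell<-\delta r\}$ and $\{\ell\leq\delta r\}$. Their signed distances are $\ell\pm\delta r$. For points of $B'_{r/4}(x)$, all three distances are attained inside $B_r'(x)$.

(b) Let $\nu_k(x)$ be the gradient of an optimal $\ell$ for $B'_{2^{-k}}(x)$. By (a),
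\[
|\nu_k(x)-\nu_{k+1}(x)|\leq C(b_k+b_{k+1}),\qquad |\nu_k(x)-\nu_k(y)|\leq Cb_k\quad\text{if }|x-y|\leq2^{-k-3}.
\]
So $\nu_k$ converges to a function $\nu$ with the stated modulus, and $\rho(y)=\nu(x)\cdot(y-x)+o(|y-x|)$ uniformly in $x\in\Gamma$. Rotate so that $\nu(0)=e_n$. Near $0$, each line parallel to $e_n$ then crosses $\Gamma$ exactly once, and the resulting graph has normal $\nu$.

(c) Let $o_m(x'',r)$ be the distance in $L^\infty(B_r''(x''))$ from $g$ to the polynomials of degree at most $m$. For $(n-1)/p<s<m+1$, the function $g$ is locally in $B^s_{p,p}$ if and only if $r^{-s}o_m(x'',r)$ is locally in $L^p(dx''\frac{dr}{r})$; see \cite[Sections 3.5.1 and 5.2]{Tr92}. This includes $p=\infty$.

Clearly $r\beta(x,r)\leq o_1(x'',r)$, and $\beta(x,r)=0$ for $|x_n-g(x'')|>Cr$. Conversely,
\[
o_1(x'',r)\leq Cr\beta(x,Cr)\quad\text{for }|x_n-g(x'')|\leq r.
\]
This is trivial unless $\beta(x,Cr)$ is small. If it is small, then (a) shows that the optimal $\ell$ has $\p_n\ell\geq c$, so that $\{\ell=0\}$ is an affine graph which approximates $g$. Integrating in $x_n$, we see that \eqref{eq:Lp} is equivalent to the local integrability of $(o_1/r^2)^p\,r=(r^{-(2-2/p)}o_1)^p\,r^{-1}$.
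\end{proof}

\section{Regularity of the Regular Free Boundary}\label{sec:fb}

The central result of this section bounds the flatness of $\Lambda_w$ by the oscillation of the metric.

\begin{prop}[Flatness estimate]\label{prop:beta}
Let $F=0$, $x_0\in\Gamma_{3/2}(w)$ and $\gamma\in(0,1)$. There are $r_0,C>0$ such that for all $x\in\R^n$ near $x_0$ and all small $r$,
\begin{equation}\label{eq:main}
\beta_{\Lambda_w}(x,r)\leq Cr^\gamma+C\sup_{y\in\Gamma_w\cap B'_{Cr}(x)}\int_0^{r_0}\min\Big\{\frac tr,\frac rt\Big\}^\gamma\omega(y,t)\frac{dt}{t}.
\end{equation}
\end{prop}

We prove it in Sections \ref{sec:comp}--\ref{sec:proofbeta}. Sections \ref{sec:cons} and \ref{sec:lip} then give the necessity part of Theorem \ref{thm:main}. In Sections \ref{sec:comp}--\ref{sec:reg}, $w$ solves \eqref{eq:viF}, and constants depend only on $n,\lambda,\sigma$ and the displayed parameters, unless stated otherwise.

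\subsection{Comparison and stability of the contact set}\label{sec:comp}

\begin{lem}[Comparison]\label{lem:comp}
Let $M=\sup_{B_1^+}|w|<\infty$. For every $\bar A$ there is a solution $h$ of \eqref{eq:vi} for $\bar A$ in $B_{3/4}^+$ such that $\|h\|_{C^{1,1/2}(B_{5/8}^+)}\leq C(M+K)$ and
\[
\sup_{B_{1/2}^+}|w-h|\leq C\big(M\|A-\bar A\|_{L^q(B_1^+)}+K\big).
\]
\end{lem}

\begin{proof}
Let $h$ be the solution for $\bar A$ which equals $w$ on the spherical part of $\p B_{3/4}^+$, and put $u=w-h$. Testing each inequality with the other solution gives
\[
\int_{B_{3/4}^+}\bar A\nabla u\cdot\nabla u\leq\int_{B_{3/4}^+}\big((\bar A-A)\nabla w-F\big)\cdot\nabla u.
\]
By Lemma \ref{lem:basic} and the choice of $q$, we obtain $\|u\|_{H^1}\leq C(M\|A-\bar A\|_{L^q}+K)$. The bound for $h$ now follows from (K1).

Let $\phi=\eta^2(\pm u-k)_+$, where $k\geq0$ and $0\leq\eta\leq1$ is a cut-off function. The functions $w\mp\phi$ and $h\pm\phi$ are at least $\min\{w,h\}$, so they are admissible. Hence
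\[
\int A\nabla(\pm u)\cdot\nabla\phi\leq\mp\int\big((A-\bar A)\nabla h+F\big)\cdot\nabla\phi.
\]
As $q>n+1$, De Giorgi's iteration gives
\[
\sup_{B_{1/2}^+}|u|\leq C\|u\|_{L^2(B_{5/8}^+)}+C\|(A-\bar A)\nabla h+F\|_{L^q(B_{5/8}^+)}.\qedhere
\]
\end{proof}

Applied in small half-balls, the lemma shows that $w$ is continuous up to $B_1'$. Below we use the interpolation inequality $\|\nabla u\|_{L^\infty}\leq C\|u\|_{L^\infty}^{1/3}\|u\|_{C^{1,1/2}}^{2/3}$ on half-balls.

\begin{lem}[Contact]\label{lem:contact}
There is $\epsilon_*>0$ such that $\sup_{B_1^+}|w+x_{n+1}|+\omega^*+K\leq\epsilon_*$ implies $w=0$ on $B_{1/2}'$.
\end{lem}

\begin{proof}
We look for $\theta\leq1/4$ and $\epsilon''\leq\epsilon'\leq1$ such that the conditions
\begin{equation}\label{eq:H}
\sup_{B_1^+}|w+x_{n+1}|\leq\epsilon',\qquad\omega^*+K\leq\epsilon''
\end{equation}
pass from $w$ to $w(\theta\,\cdot)/(a\theta)$ for some $a\in[1/2,2]$.

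Take $h$ from Lemma \ref{lem:comp} with $\bar A=A_{0,1}$. In $B_{1/2}^+$ we have $|h+x_{n+1}|\leq C\epsilon'$, hence $|\nabla h+e|\leq C(\epsilon')^{1/3}$. For small $\epsilon'$ this gives $\bar A\nabla h\cdot e<0$, and so $h=0$ on $B'_{1/2}$. Thus $h+x_{n+1}$ solves a constant coefficient equation with zero Dirichlet data on $B_{1/2}'$. Consequently, $|h+ax_{n+1}|\leq C\epsilon'|x|^2$ in $B_{1/4}^+$ for some $a$ with $|a-1|\leq C\epsilon'$. Therefore
\[
\sup_{B_\theta^+}|w+ax_{n+1}|\leq C\epsilon'\theta^2+C\epsilon''\leq\epsilon'a\theta,
\]
if we choose $\theta$, $\epsilon'$ and $\epsilon''$ small in this order. The rescaling does not increase $\omega^*$ or $K$.

By iteration, \eqref{eq:H} implies $\sup_{B^+_{\theta^k}}|w|\leq2(2\theta)^k$, hence $w(0)=0$. It remains to apply this in $B_{1/2}^+(x)$ for each $x\in B_{1/2}'$.
\end{proof}

\begin{cor}[Localization]\label{cor:loc}
For each $t\in(0,1)$ there is $\epsilon>0$ with the following property. If $|\nabla\ell|=1$, $|\ell(0)|\leq1$ and $\sup_{B_1^+}|w-U_{\bar A,\ell}|+\omega^*+K\leq\epsilon$, then $w>0$ on $B_{1/2}'\cap\{\ell\geq t\}$ and $w=0$ on $B_{1/2}'\cap\{\ell\leq-t\}$.
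\end{cor}

\begin{proof}
The first statement holds for $\epsilon<t^{3/2}$. If $\ell(x)\leq-t$, then $U_{\bar A,\ell}(x)=0$ and $\nabla U_{\bar A,\ell}(x)=-ae$ with $a\geq ct^{1/2}$. So Lemma \ref{lem:contact} applies to $w(x+r\,\cdot)/(ar)$, if first $r$ and then $\epsilon$ are chosen small depending on $t$.
\end{proof}

\subsection{Improvement of flatness}

\begin{lem}[Linearization]\label{lem:lin}
Let $h$ solve \eqref{eq:vi} with $A=I$, and let $|h-w_{3/2}|\leq\eta\leq1$ in $B_1^+$. Then there is a solution $v$ of the linear problem in $B_{1/8}$ with
\[
|v|\leq\eta,\qquad|h-w_{3/2}-v|\leq C\eta^{4/3}\quad\text{in }B_{1/8}^+.
\]
\end{lem}

\begin{proof}
We may assume that $\eta$ is small. Extend $h$ evenly and put $u=h-w_{3/2}$. By (K1) and interpolation, $|\nabla u|\leq C\eta^{1/3}$ in $B_{3/4}^+$. On $S_0$ we have $\p_{n+1}w_{3/2}=-\frac32|x_n|^{1/2}$. So for $t=C\eta^{2/3}$ with $C$ large, $h$ vanishes on $S_{-t}\cap B_{3/4}$ and is positive on $B_1'\setminus S_t$. Thus $u$ vanishes on $S_{-t}\cap B_{3/4}$ and is harmonic off $S_t$.

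Both $h$ and $w_{3/2}$ are superharmonic. On $\{u>0\}$ the function $h$ is harmonic, and on $\{u<0\}$ the function $w_{3/2}$ is harmonic. Hence $|u|$ is subharmonic. We compare it with its harmonic replacement in $B_{1/2}(-te_n)\setminus S_{-t}$, and apply (K3) with $k=0$. This gives
\[
|u|\leq\psi:=C\eta\,w_{1/2}(\cdot+te_n)\quad\text{in }\overline{B_{1/8}}.
\]
On $S_t$ we have $\psi\leq m:=C\eta(2t)^{1/2}\leq C\eta^{4/3}$.

Let $v$ be harmonic in $B_{1/8}\setminus S_0$ with boundary values $\sgn(u)(|u|-m)_+$. These are continuous and vanish on $S_0$. The maximum principle gives $|v|\leq\min\{\eta,\psi\}$. Hence $|u-v|\leq2m$ on the boundary of $B_{1/8}\setminus S_t$. As $u-v$ is harmonic in this domain, the bound holds in all of $B_{1/8}$.
\end{proof}

\begin{defi}
Let $x\in\Gamma_w$. We say that $w$ is \emph{$\epsilon$-flat} in $B_r^+(x)$ if $\omega^*(x,r)\leq\epsilon$ and there is an affine $\ell$ with $a:=|\nabla\ell|>0$, $|\ell(x)|\leq ar$ and
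\[
\sup_{B_r^+(x)}|w-U_{A_{x,r},\ell}|+Kr^{3/2+\sigma}\leq\epsilon(ar)^{3/2}.
\]
\end{defi}

For small $\epsilon$ this implies $\sup_{B_r^+(x)}|w|\sim(ar)^{3/2}$.

\begin{prop}[Improvement of flatness]\label{prop:iter}
For $\gamma\in(0,1)$ there are $\theta,\bar\epsilon\in(0,1/4)$ and $C_0,C>0$ with the following property. Let $w$ be $\epsilon$-flat in $B_{r_0}^+(x)$ with affine function $\ell_0$, where $\epsilon\leq\bar\epsilon$. Put $r_k=\theta^kr_0$. Then there are affine functions $\ell_k$ with slopes $a_k=|\nabla\ell_k|>0$ such that, with
\[
\delta_k=\omega(x,r_k)+Kr_k^\sigma a_k^{-3/2},\qquad\epsilon_0=\epsilon,\qquad\epsilon_{k+1}=\theta^\gamma\epsilon_k+C_0\delta_k,
\]
the following hold for all $k\geq0$:
\begin{itemize}
\item[(a)] $\sup_{B_{r_k}^+(x)}|w-U_{A_{x,r_k},\ell_k}|\leq\epsilon_k(a_kr_k)^{3/2}$ and $|\ell_k(x)|\leq a_kr_k$,
\item[(b)] $\sup_{B'_{r_k}(x)}|\ell_{k+1}-\ell_k|\leq C\epsilon_{k+1}a_kr_k$, and hence $|a_{k+1}/a_k-1|\leq C\epsilon_{k+1}$,
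\item[(c)] $\theta^{\sigma/3}\leq a_{k+1}/a_k\leq\theta^{\gamma-1}$,
\item[(d)] $Kr_k^\sigma a_k^{-3/2}\leq\epsilon\theta^{k\sigma/2}$ and $\epsilon_k\leq C\epsilon$.
\end{itemize}
\end{prop}

\begin{proof}
We argue by induction. Property (c) up to the index $k-1$ gives the first part of (d) up to the index $k$. So $\delta_j\leq2\epsilon$ for $j\leq k$, and $\epsilon_{j}\leq\epsilon(1+2C_0/(1-\theta^\gamma))$ for $j\leq k+1$. After rescaling we may assume that $x=0$ and $r_k=a_k=1$. Write $\ell=\ell_k$ and $\bar A=A_{0,1}$. We will choose $\theta$, $C_0$ and $\bar\epsilon$ in this order.

\emph{Step 1: Reduction to the Laplacian.} Since $0\in\Gamma_w$, Corollary \ref{cor:loc} gives $|\ell(0)|\leq\theta/4$ for small $\bar\epsilon$. By Lemma \ref{lem:comp} there is a solution $h$ for $\bar A$ with
\[
|w-h|\leq C\delta_k,\qquad|h-U_{\bar A,\ell}|\leq\eta:=\epsilon_k+C\delta_k\qquad\text{in }B_{1/2}^+.
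\]
Let $x_*$ be the point of $\{\ell=0\}$ closest to $0$, and let $T$ be as in \eqref{eq:T}. Then $T(B_c^+)\subset B_{1/2}^+$ and $T^{-1}(B_\theta^+)\subset B_{C\theta}^+$, where $c$ and $C$ do not depend on $\theta$.

\emph{Step 2: The new model.} We apply Lemma \ref{lem:lin} to $h\circ T$ in $B_c^+$, and then (K3) with $k=1$. By \eqref{eq:first},
\[
h\circ T=w_{3/2}+(b_0+b''\cdot x'')w_{1/2}+b_nw_{3/2}+O(\eta\theta^{5/2}+\eta^{4/3})\quad\text{in }B_{C\theta}^+,
\]
with coefficients of size $O(\eta)$. Put $m=\frac23(b_0+b''\cdot x''+b_nx_n)$ and $\zeta=x_n+ix_{n+1}$. Then
\[
U_{I,x_n+m}=\Ree\Big(\zeta+\tfrac23(b_0+b''\cdot x''+b_n\zeta)+O(\eta^2)\Big)^{3/2}.
\]
The map $\zeta\mapsto\zeta^{3/2}$ is $C^{1,1/2}$ on the closed upper half-plane. Hence the three leading terms of $h\circ T$ add up to $U_{I,x_n+m}+O(\eta^{3/2})$.

Define $\ell_{k+1}=\ell+m\circ T^{-1}$. Using \eqref{eq:means} to replace $\bar A$ by $A_{0,\theta}$, we obtain
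\[
\sup_{B_\theta^+}|w-U_{A_{0,\theta},\ell_{k+1}}|\leq C_1(\theta^{5/2}+\eta^{1/3})\eta+C(\theta)\delta_k,
\]
where $C_1$ is independent of $\theta$.

\emph{Step 3: Choice of the constants.} Fix $\theta$ with $C_1\theta^{1-\gamma}\leq1/4$. If $C_1\eta^{1/3}\leq\theta^{3/2+\gamma}/4$ and $C_0=C_0(\theta)$ is large, the right hand side is at most $\frac12\theta^{3/2}\epsilon_{k+1}$. Moreover, $|\ell_{k+1}-\ell|\leq C\eta\leq C\epsilon_{k+1}$ on $B_1'$, which is (b). For small $\bar\epsilon$ this gives (c), as well as $a_{k+1}^{3/2}\geq1/2$ and $|\ell_{k+1}(0)|\leq\theta/4+C\epsilon\leq a_{k+1}\theta$. So (a) holds for $k+1$.
\end{proof}

\subsection{Regular points are flat}\label{sec:reg}

\begin{lem}[Dichotomy]\label{lem:dich}
For $\kappa\in(3/2,2)$ and $\epsilon>0$ there are $\vartheta,\eta\in(0,1/4)$ with the following property. Let $0\in\Gamma_w$, $M=\sup_{B_1^+}|w|<\infty$, $\omega^*\leq\eta$ and $K\leq\eta M$. Then either $\sup_{B_\vartheta^+}|w|\leq\vartheta^\kappa M$, or $w$ is $\epsilon$-flat in $B_r^+$ for some $r\in[\eta,1]$.
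\end{lem}

\begin{proof}
Fix $\vartheta$ with $4C\vartheta^2<\vartheta^\kappa$, where $C$ is the constant in (K2). Suppose that the statement fails for $\eta=1/j$ and solutions $w^j$ with $M=1$. By Lemma \ref{lem:comp}, along a subsequence the means of the metrics converge to some $\bar A$, and $w^j$ converges uniformly in $B_{1/2}^+$ to a solution $h$ for $\bar A$.

We have $h(0)=0$ and $h\geq0$ on $B'_{1/2}$. By the Signorini conditions, $\nabla h(0)=-ae$ with $a\geq0$. If $a>0$, then Lemma \ref{lem:contact} applies to $w^j(r\,\cdot)/(ar)$ for a fixed small $r$ and large $j$. This contradicts $0\in\Gamma_{w^j}$. So $\nabla h(0)=0$, and we can apply (K2) in $B_{1/2}^+$.

In the first case of (K2), $\sup_{B_\vartheta^+}|w^j|\leq\vartheta^\kappa$ for large $j$. In the second case there are a fixed $r>0$ and a linear $\ell\neq0$ with $\sup_{B_r^+}|h-U_{\bar A,\ell}|\leq\frac\epsilon2(|\nabla\ell|r)^{3/2}$. Then $w^j$ is $\epsilon$-flat in $B_r^+$ for large $j$. Both cases give a contradiction.
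\end{proof}

\begin{prop}\label{prop:open}
Let $x_0\in\Gamma_w$ with $\kappa_{x_0}<3/2+\sigma$, and let $\epsilon>0$. Then there is $r_0>0$ such that $w$ is $\epsilon$-flat in $B_{r_0}^+(x)$ for all $x\in\Gamma_w\cap B'_{r_0}(x_0)$, with the same affine function. If $\epsilon$ is small, $w$ vanishes to order exactly $3/2$ at all these points.
\end{prop}

\begin{proof}
Choose $\kappa$ with $\max\{\kappa_{x_0},3/2\}<\kappa<3/2+\sigma$, and apply Lemma \ref{lem:dich} with a small $\epsilon'$. Let $\omega^*(x_0,R_0)\leq\eta$, $R_j=\vartheta^jR_0$ and $M_j=\sup_{B_{R_j}^+(x_0)}|w|$. If $w$ is not $\epsilon'$-flat in any $B_R^+(x_0)$, then for all $j$,
\[
M_{j+1}\leq\max\{\vartheta^\kappa M_j,\ \eta^{-1}KR_j^{3/2+\sigma}\}.
\]
Hence $M_jR_j^{-\kappa}$ is bounded, which contradicts $\kappa_{x_0}<\kappa$.

So $w$ is $\epsilon'$-flat in some $B_R^+(x_0)$, with an affine function $\ell$ of slope $a$. Put $r_0=R/2$. By Corollary \ref{cor:loc}, $|\ell|\leq ar_0$ on $\Gamma_w\cap B_{r_0}'(x_0)$. By \eqref{eq:means}, $w$ is then $C\epsilon'$-flat in $B_{r_0}^+(x)$ at each of these points $x$.

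In Proposition \ref{prop:iter} we have $\delta_k\to0$. Thus $\epsilon_k\to0$ and $a_{k+1}/a_k\to1$. By (a), the supremum of $|w|$ over $B_r^+(x)$ is $r^{3/2+o(1)}$. The same holds for its $L^2$ means over half-balls and half-annuli.
\end{proof}

\subsection{Proof of Proposition \ref{prop:beta}}\label{sec:proofbeta}

In Steps 1--3 we allow $F\neq0$ and assume $\kappa_{x_0}<3/2+\sigma$. Take $r_0$ from Proposition \ref{prop:open} for a small $\epsilon$. We apply Proposition \ref{prop:iter} at each $y\in\Gamma_w\cap B_{r_0}'(x_0)$, and write $\ell_k^y$, $a_k^y$, $\epsilon_k(y)$, $\delta_k(y)$ for the resulting quantities. Put
\[
\E_k(y)=\epsilon\theta^{\gamma k}+\sum_{j\geq0}\theta^{\gamma|j-k|}\delta_j(y)\leq C\epsilon.
\]
Solving the recursion for $\epsilon_j$ and exchanging the order of summation gives
\[
\sum_{j\geq k}\theta^{\gamma(j-k)}\epsilon_j(y)\leq C\E_k(y).
\]

\emph{Step 1: The model nearly vanishes at its center.} By (c) we have $a_j^yr_j\leq\theta^{\gamma(j-k)}a_k^yr_k$ for $j\geq k$. So $\ell_j^y(y)\to0$ by (a), and summing (b) yields
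\begin{equation}\label{eq:center}
|\ell_k^y(y)|\leq C\E_k(y)\,a_k^yr_k\leq a_k^yr_k/100.
\end{equation}

\emph{Step 2: Comparison of neighboring models.} Let $x\in\Gamma_w\cap B'_{r_0/2}(x_0)$ and $y\in\Gamma_w\cap B'_{r_k/4}(x)$. Write $a=a_k^x$ and $\nu=\nabla\ell_k^x/a$. At the point $y+r_k\nabla\ell_k^y/(2a_k^y)\in B'_{r_k}(x)$ we have $c(a_k^yr_k)^{3/2}\leq w\leq C(ar_k)^{3/2}$. Thus $a_k^y\leq Ca$.

The ball $D=B'_{r_k/8}(x+r_k\nu/2)$ lies in $B'_{r_k}(x)\cap B'_{r_k}(y)$, and $w\sim(ar_k)^{3/2}$ on $D$. The traces of the two models are $(\ell_k^x)_+^{3/2}$ and $(\ell_k^y)_+^{3/2}$. So (a) gives
\[
|w^{2/3}-\ell_k^x|+|w^{2/3}-\ell_k^y|\leq C(\epsilon_k(x)+\epsilon_k(y))\,ar_k\quad\text{on }D.
\]
The affine function $\ell_k^x-\ell_k^y$ therefore satisfies the same bound on $B'_{r_k}(x)$, with a larger $C$. Together with \eqref{eq:center} we get
\[
|\ell_k^x(y)|\leq C(\E_k(x)+\E_k(y))\,ar_k.
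\]

\emph{Step 3: Flatness.} Let $\delta=C\sup\{\E_k(y)|\ y\in\Gamma_w\cap B'_{r_k/4}(x)\}$, which is small. By Step 2, the two convex sets $B'_{r_k/4}(x)\cap\{\pm\ell_k^x>\delta ar_k\}$ do not meet $\Gamma_w$. They contain the points $x\pm r_k\nu/8$. By Corollary \ref{cor:loc} with $t=1/10$, the first point lies outside $\Lambda_w$ and the second lies in $\Lambda_w$. The same is then true of the two sets, and so
\begin{equation}\label{eq:discrete}
\beta(x,r_k/4)\leq C\sup_{y\in\Gamma_w\cap B'_{r_k/4}(x)}\E_k(y).
\end{equation}

\emph{Step 4: Conclusion.} If $F=0$, then \eqref{eq:means} gives $\delta_j(y)\leq C\int_{r_j}^{r_{j-1}}\omega(y,t)\frac{dt}t$ for $j\geq1$. Now let $x\in\R^n$ be near $x_0$. If $B_r'(x)$ does not meet $\Gamma_w$, there is nothing to prove. Otherwise we apply \eqref{eq:discrete} at a point of $\Gamma_w\cap B_r'(x)$, with $r_{k+1}<8r\leq r_k$, and use \eqref{eq:mono}. This proves \eqref{eq:main}. \qed

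\subsection{VMO, Dini, H\"older and Sobolev metrics}\label{sec:cons}

Let $F=0$ and $x_0=0\in\Gamma_{3/2}(w)$. From now on constants may depend on $w$ and $A$.

\emph{VMO metrics.} By dominated convergence, the right hand side of \eqref{eq:main} tends to zero uniformly as $r\to0$. This is the necessity in Theorem \ref{thm:main} (iv).

\emph{Dini and H\"older metrics.} If $\omega(y,t)\leq C\mu(t)$ with $\int_0^1\mu(t)\frac{dt}t<\infty$, then the right hand side of \eqref{eq:main} is bounded by a quantity which is summable over $r=2^{-k}$. By Lemma \ref{lem:geom} (b), $\Gamma_w$ is a $C^1$ graph near $0$. If $\mu(t)=Ct^\alpha$, we choose $\gamma>\alpha$ and get $\beta(x,r)\leq Cr^\alpha$. So the graph is $C^{1,\alpha}$, which is the necessity in (ii).

\emph{Sobolev metrics.} Let $A\in W^{1,p}$ with $n+1\leq p<\infty$. Choose $\gamma\in(1-1/p,1)$. Then choose $s<n+1$ so close to $n+1$ that $\frac1s\leq\frac1q+\frac1{n+1}$ and $\frac{n+1}s<1+\gamma$. Let $G^s$ be the Hardy--Littlewood maximal function of $|\nabla A|^s\chi_{B_1^+}$. As $s<p$, we have $G\in L^p(\R^{n+1})$. For $x\in\R^n$ and $y\in B'_{Cr}(x)$, the Sobolev--Poincar\'e inequality gives
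\[
\omega(y,t)\leq Ct\Big(\fint_{B_t^+(y)}|\nabla A|^s\Big)^{1/s}\leq
\begin{cases}Ct\,G(x,t)&\text{if }t\geq r,\\ Ct\,(r/t)^{(n+1)/s}G(x,r)&\text{if }t\leq r.\end{cases}
\]
Inserting this into \eqref{eq:main}, we find
\[
\frac{\beta(x,r)}{r}\leq Cr^{\gamma-1}+CG(x,r)+C\int_1^\infty u^{-\gamma}G(x,ur)\,du.
\]
By Minkowski's inequality, the last integral has $L^p(dx\,dr)$ norm at most $\|G\|_{L^p}\int_1^\infty u^{-\gamma-1/p}du<\infty$. The first term is locally in $L^p$ as well. Hence \eqref{eq:Lp} holds. For $p=n+1$ this is the necessity in (iii). For $p>n+1$ the metric is H\"older continuous, so $\Gamma_w$ is a $C^1$ graph, and Lemma \ref{lem:geom} (c) gives the necessity in (i).

\subsection{Lipschitz metrics}\label{sec:lip}

It remains to treat $p=\infty$. We already know that $\Lambda_w=\{x_n\leq g(x'')\}$ near $0$ with $g\in C^{1,3/4}$. By the characterization of Besov spaces quoted in the proof of Lemma \ref{lem:geom}, it suffices to show that
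\begin{equation}\label{eq:zyg}
o_2(x'',r)\leq Cr^2
\end{equation}
for $x''$ near $0$ and small $r$. The constants below are uniform in $x\in\Gamma_w$ near $0$.

\emph{Step 1: First order expansion.} We use Proposition \ref{prop:iter} with $\gamma=3/4$. Then $\epsilon_k\leq Cr_k^{3/4}$. By (b), $a_k\sim1$, and $\ell_k^x$ converges to an affine function $\ell_x$ with $\ell_x(x)=0$ and $|\ell_k^x-\ell_x|\leq Cr_k^{7/4}$ on $B'_{r_k}(x)$. Consequently,
\[
\sup_{B_r^+(x)}|w-U_{A(x),\ell_x}|\leq Cr^{9/4}.
\]
In particular, $\nabla\ell_x$ is a positive multiple of the normal $\nu(x)$.

\emph{Step 2: Second order expansion.} We claim that for each small $r$ there is a homogeneous quadratic polynomial $Q_{x,r}$, with coefficients bounded by $Cr^{-1/4}$, such that
\begin{equation}\label{eq:second}
|w(y)^{2/3}-\ell_x(y)-Q_{x,r}(y-x)|\leq Cr^2\quad\text{if }y\in B_r'(x),\ \nu(x)\cdot(y-x)\geq r/10.
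\end{equation}
By \eqref{eq:T} we may assume that $x=0$, $A(0)=I$ and $U_{A(x),\ell_x}=w_{3/2}$. Let $s_j=2^{-j}s_0$ with $s_0$ small. We apply Lemma \ref{lem:comp} with $\bar A=I$ in $B^+_{16s_j}$, and then Lemma \ref{lem:lin} with $\eta=Cs_j^{3/4}$. As $\eta^{4/3}\leq Cs_j$, we obtain solutions $v_j$ of the linear problem in $B_{s_j}$ with
\[
|v_j|\leq Cs_j^{9/4},\qquad|w-w_{3/2}-v_j|\leq Cs_j^{5/2}\quad\text{in }B_{s_j}^+.
\]
Let $P_j$ be the polynomial of $v_j$ from (K3) with $k=2$. Its coefficients of degree $d$ are $O(s_j^{7/4-d})$.

Now apply (K3) to $v_j-v_{j-1}$, which is $O(s_j^{5/2})$ in $B_{s_j}$. The coefficients of degree $d$ of $P_j-P_{j-1}$ are $O(s_j^{2-d})$, and the remainder is at most $C|y|^{7/2}/s_j$. Summing the remainders over the indices up to $j$ gives
\[
|v_j-w_{1/2}P_j|\leq Cs_j^{5/2}\quad\text{in }B_{s_j/2}.
\]
For $d\leq1$ the coefficients of $P_j$ tend to zero as $j\to\infty$. Summing their increments over the indices above $j$ shows that they are $O(s_j^{2-d})$. So the terms of degree at most one can be absorbed into the error.

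Let $\tilde Q_j$ be the quadratic part of $P_j$, restricted to $\{y_{n+1}=0,\ y_n\geq0\}$, where it is a polynomial in $y'$. On this half-space,
\[
w=y_n^{3/2}+y_n^{1/2}\tilde Q_j+O(s_j^{5/2})\quad\text{in }B'_{s_j/2}.
\]
Where $y_n\geq cs_j$ we have $\tilde Q_j/y_n=O(s_j^{3/4})$, and hence $w^{2/3}=y_n+\frac23\tilde Q_j+O(s_j^2)$. This proves \eqref{eq:second}.

\emph{Step 3: Conclusion.} We compare the expansions at two points on a common ball, as in \cite[Section 5]{DSS15}. Let $\bar x\in\Gamma_w\cap B'_{r/4}(x)$. For small $r$, the estimates \eqref{eq:second} for $x$ and for $\bar x$ both hold on $B'_{r/8}(x+r\nu(x)/2)$. The two quadratic polynomials differ by $O(r^2)$ on this ball, and hence on $B_r'(x)$. The second one vanishes at $\bar x$, so
\[
|\ell_x(\bar x)+Q_{x,r}(\bar x-x)|\leq Cr^2.
\]
Put $\xi=\bar x''-x''$. We have
\[
\ell_x(\bar x)=\p_n\ell_x\cdot\big(g(x''+\xi)-g(x'')-\nabla g(x'')\cdot\xi\big),\qquad \p_n\ell_x\sim1.
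\]
Since $g\in C^{1,3/4}$, we also have $Q_{x,r}(\bar x-x)=Q_{x,r}(\xi,\nabla g(x'')\cdot\xi)+O(r^{5/2})$. Thus $g(x''+\xi)$ differs from a quadratic polynomial in $\xi$ by $O(r^2)$ for $|\xi|\leq cr$. This is \eqref{eq:zyg}, and the necessity part of Theorem \ref{thm:main} is proved. \qed

\section{Prescribing the Regular Free Boundary}\label{sec:converse}

In this section we construct a metric and a solution with a given contact set. Let $\Lambda\subset\R^n$ be closed, let $0\in\Gamma=\p\Lambda$, and let $\rho$ be the signed distance. For $x\in\R^{n+1}$ we put $d(x)=\dist(x,\Gamma)=|\rho(x')+ix_{n+1}|$.

\begin{prop}\label{prop:construct}
Assume that near the origin one of the following holds:
\begin{itemize}
\item[(a)] $\Lambda$ is vanishing Reifenberg flat. In this case put $b(x)=\beta(x',20d(x))$.
\item[(b)] $\Lambda=\{x_n\leq g(x'')\}$ with $g\in B^2_{\infty,\infty}$. In this case put $b(x)=d(x)$.
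\end{itemize}
Then for small $R$ there are a metric $A$, smooth in $\overline{B_R^+}\setminus\Gamma$, and a solution $w$ of \eqref{eq:vi} in $B_R^+$ with $\Lambda_w=\Lambda\cap B_R'$ and $\Gamma_w=\Gamma_{3/2}(w)$. They satisfy
\begin{equation}\label{eq:Aest}
|A-I|+d\,|\nabla A|\leq Cb,\qquad|D^kw|\leq Cd^{3/2-k}\quad(k\leq2).
\end{equation}
\end{prop}

\begin{proof}
For a function $W$ with values in $\R^n$ put $X(W)=(\p_{n+1}W,-\dv'W)$. This vector field is always divergence free. We construct $w$ and $W$ such that $X(W)$ is close to $\nabla w$. Throughout, $R$ is so small that $b$ is small in $B_{2R}^+$.

\emph{Step 1: Local models.} Let $\varrho$ be a smooth function of $x'$ with $|\nabla\varrho|=1$. Put $H=\Delta\varrho$, $\zeta=\varrho(x')+ix_{n+1}$ and
\[
f(\zeta)=\tfrac1{10}\overline{\zeta^{5/2}}-\tfrac14\bar\zeta\,\zeta^{3/2},\qquad\Phi=\zeta^{3/2}+Hf(\zeta).
\]
We define $w_\varrho=\Ree\Phi$ and $W_\varrho=(\Imm\Phi)\nabla\varrho$. On $\R^n$, the function $w_\varrho$ vanishes where $\varrho<0$, and $W_\varrho$ vanishes where $\varrho>0$.

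We have $2\p_{\bar\zeta}f=-i\Imm\zeta^{3/2}$. With $\zeta=t+ix_{n+1}$ and $H$ held fixed, this means that
\[
\p_t\Ree\Phi=\p_{n+1}\Imm\Phi,\qquad\p_{n+1}\Ree\Phi+\p_t\Imm\Phi=-H\Imm\zeta^{3/2}.
\]
The chain rule then gives
\begin{equation}\label{eq:err}
X(W_\varrho)-\nabla w_\varrho=-\big((\Ree f)\nabla H,\ (H^2+\nabla\varrho\cdot\nabla H)\Imm f\big).
\end{equation}

\emph{Step 2: Whitney covering.} Choose points $x_j\in\overline{B_R^+}\setminus\Gamma$ and radii $r_j=d(x_j)/10$ such that the balls $B_{r_j}(x_j)$ have bounded overlap and carry a partition of unity $\eta_j\geq0$ on $\overline{B_R^+}\setminus\Gamma$ with $|D^k\eta_j|\leq Cr_j^{-k}$. Let $D_j=B_{r_j}(x_j)\cap\{x_{n+1}\geq0\}$, and let $p_j\in\Gamma$ be a point closest to $x_j$. On $D_j$ we have $d\sim r_j$. We choose functions $\varrho_j$ as in Step 1 such that
\begin{align}
|\varrho_j(x')-\rho(x')|&\leq Cb(x)r_j&&\text{for }x\in D_j,\label{eq:r1}\\
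|D^k(\varrho_i-\varrho_j)(x')|&\leq Cb(x)r_j^{1-k}&&\text{for }x\in D_i\cap D_j,\ k\leq4.\label{eq:r2}
\end{align}

In case (a), let $\varrho_j$ be an optimal affine function for $\beta(p_j,100r_j)$. By Lemma \ref{lem:geom} (a), it differs from $\rho$ by at most $100r_j\beta(p_j,100r_j)$ on $B'_{25r_j}(p_j)$. If $D_i$ and $D_j$ meet, the two balls of this type share a ball of radius $r_j$. So \eqref{eq:r1} and \eqref{eq:r2} follow from \eqref{eq:mono}. Here $H=0$, and the error \eqref{eq:err} vanishes.

In case (b), choose a quadratic polynomial $P_j$ with $|g-P_j|\leq Cr_j^2$ on $B''_{100r_j}(p_j'')$. As $g\in C^{1,3/4}$, we have $|\nabla P_j|\leq C$ on this ball and $|D^2P_j|\leq Cr_j^{-1/4}$. Let $\varrho_j$ be the signed distance to the graph of $P_j$. It is smooth in $B'_{25r_j}(p_j)$ and satisfies \eqref{eq:r1}. By scaling,
\[
|D^k\varrho_j|\leq Cr_j^{-(k-1)/4}\quad\text{for }1\leq k\leq4.
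\]
Suppose that $D_i$ and $D_j$ meet. After dilation by $1/r_j$, the polynomials $P_i$ and $P_j$ have small Hessians, and their coefficients differ by $O(r_j)$. The signed distance on a fixed ball depends smoothly on these coefficients, by the implicit function theorem. This gives \eqref{eq:r2}. The error \eqref{eq:err} is $O(r_j^{-1/2}r_j^{5/2})=O(r_j^2)$, and its gradient is $O(r_j)$.

Write $w_j=w_{\varrho_j}$ and $W_j=W_{\varrho_j}$. By \eqref{eq:r1}, on $D_j$ we have $|\varrho_j+ix_{n+1}|\sim d$, and on $D_j\cap\R^n$ the functions $\varrho_j$ and $\rho$ have the same sign. In both cases we conclude:
\begin{itemize}
\item $|\nabla w_j|\sim d^{1/2}$ and $|D^kw_j|+|D^kW_j|\leq Cd^{3/2-k}$ on $D_j$, for $k\leq2$.
\item $w_j=0$ and $\p_{n+1}w_j\leq-cd^{1/2}$ on $D_j\cap\Lambda$.
\item $w_j\geq cd^{3/2}$ and $W_j=0$ on $(D_j\cap\R^n)\setminus\Lambda$.
\item $|D^k(X(W_j)-\nabla w_j)|\leq Cb\,d^{1/2-k}$ on $D_j$, for $k\leq1$.
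\item $|D^k(w_i-w_j)|+|D^k(W_i-W_j)|\leq Cb\,d^{3/2-k}$ on $D_i\cap D_j$, for $k\leq2$.
\end{itemize}

\emph{Step 3: Gluing.} Put $w=\sum\eta_jw_j$, $W=\sum\eta_jW_j$, $X=X(W)$ and $E=X-\nabla w$. On $D_j$ we have $w-w_j=\sum_i\eta_i(w_i-w_j)$, and likewise for $W$. Hence $|\nabla w|\sim d^{1/2}$, the bounds for $w$ in \eqref{eq:Aest} hold, and
\begin{equation}\label{eq:E}
|E|+d\,|\nabla E|\leq Cb\,d^{1/2}.
\end{equation}
Both $w$ and $X$ extend continuously by zero to $\Gamma$. On $\Lambda\cap B_R'$ we have $w=0$ and $X\cdot e\leq0$. On $B_R'\setminus\Lambda$ we have $w\geq cd^{3/2}$ and $W=0$, and so $X\cdot e=0$.

\emph{Step 4: The metric.} Define
\[
A=I+\frac{E\otimes\nabla w+\nabla w\otimes E}{|\nabla w|^2}-\frac{E\cdot\nabla w}{|\nabla w|^4}\,\nabla w\otimes\nabla w.
\]
This matrix is symmetric and satisfies $A\nabla w=X$. By \eqref{eq:E} it satisfies \eqref{eq:Aest}, so it is uniformly elliptic. Since $\dv X=0$, for every admissible $v$ we have
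\[
\int_{B_R^+}A\nabla w\cdot\nabla(v-w)=-\int_{B_R'}(X\cdot e)(v-w)=-\int_{B_R'\cap\Lambda}(X\cdot e)\,v\geq0.
\]
Thus $w$ is a solution with contact set $\Lambda\cap B_R'$. By flatness, for $x\in\Gamma$ the ball $B_r'(x)$ contains points outside $\Lambda$ with $d\sim r$. Hence $\kappa_x=3/2$.
\end{proof}

\begin{proof}[Proof of the sufficiency in Theorem \ref{thm:main}]
We apply Proposition \ref{prop:construct}. In case (iv) we have $b\to0$ as $d\to0$, so $A$ extends continuously by $I$ to $\Gamma$. In case (ii) we have $b\leq Cd^\alpha$, and \eqref{eq:Aest} gives $A\in C^{0,\alpha}$. In case (i) with $p=\infty$ we use alternative (b), and \eqref{eq:Aest} gives $|\nabla A|\leq C$.

In the remaining cases \eqref{eq:Lp} holds with $n+1\leq p<\infty$, and hence also with $p=n+1$. By \eqref{eq:mono},
\[
\beta(x,r)^{n+1}\leq C\int_{2r}^{3r}\int_{B_r'(x)}\Big(\frac{\beta(y,t)}t\Big)^{n+1}dy\,dt.
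\]
This tends to zero uniformly as $r\to0$, so alternative (a) applies. Again by \eqref{eq:mono},
\[
|\nabla A(x)|^p\leq\frac C{d(x)}\int_{20d(x)}^{40d(x)}\Big(\frac{\beta(x',t)}t\Big)^pdt.
\]
For fixed $x'$ and $t$, only points with $x_{n+1}\leq t$ and $d(x)\sim t$ contribute. Integrating over $x\in B_R^+$, we see that $\int|\nabla A|^p$ is bounded by a multiple of the integral in \eqref{eq:Lp}. As $A$ is smooth in the open half-ball, it belongs to $W^{1,p}(B_R^+)$.
\end{proof}

\section{Optimal Regularity}\label{sec:opt}

In this section $F=0$. We prove a growth estimate at all free boundary points, regular or not, and then show that the Dini condition cannot be weakened.

\subsection{Growth estimates}

\begin{prop}\label{prop:growth}
Let $w$ solve \eqref{eq:vi} with $A\in\mathrm{VMO}$. For $x\in\Gamma_w\cap B_{1/2}'$ and $r\leq1/4$,
\[
\sup_{B_r^+(x)}|w|\leq Cr^{3/2}\exp\Big(C\int_r^{1/4}\omega(x,t)\frac{dt}t\Big)\|w\|_{L^2(B_1^+)},
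\]
where $C$ depends only on $n$, $\lambda$ and the VMO modulus of $A$.
\end{prop}

\begin{proof}
Let $\|w\|_{L^2(B_1^+)}=1$, so that $|w|\leq C$ in $B_{3/4}^+$. Take $\bar\epsilon$ from Proposition \ref{prop:iter} with $\gamma=1/2$. Take $\vartheta,\eta$ from Lemma \ref{lem:dich} with $\kappa=7/4$ and $\epsilon=\bar\epsilon$. Choose $R_0\leq1/4$ with $\omega^*(x,R_0)\leq\eta$, and apply the lemma successively at the radii $R_j=\vartheta^jR_0$.

As long as the first alternative holds, $\sup_{B_{R_j}^+(x)}|w|\leq CR_j^{3/2}$. If it always holds, we are done. If it first fails at $R_j$, then $w$ is $\bar\epsilon$-flat in $B_{r_0}^+(x)$ for some $r_0\in[\eta R_j,R_j]$. The claimed bound holds for $r\geq r_0$, and in particular $a_0\leq C$. Proposition \ref{prop:iter} gives $\sup_{B_{r_k}^+(x)}|w|\leq C(a_kr_k)^{3/2}$, where
\[
a_k\leq a_0\exp\Big(C\sum_{i\leq k}\epsilon_i\Big)\leq C\exp\Big(C\sum_{i<k}\omega(x,r_i)\Big)\leq C\exp\Big(C\int_{r_k}^{r_0}\omega(x,t)\frac{dt}t\Big).\qedhere
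\]
\end{proof}

Together with Section \ref{sec:cons}, this proves Theorem \ref{thm:dini} (i). It also yields the optimal H\"older regularity of solutions, including the endpoint $\alpha=1/2$ suggested in \cite[Section 2.1]{KRS17a}. This consequence is not new: see \cite{RS17} for $\alpha<1/2$, while the endpoint also follows from the growth estimate in \cite{JPS}.

\begin{cor}
If $A\in C^{0,\alpha}$ with $\alpha\in(0,1/2]$, then $\|w\|_{C^{1,\alpha}(B_{1/4}^+)}\leq C\|w\|_{L^2(B_1^+)}$.
\end{cor}

\begin{proof}
Let $\|w\|_{L^2(B_1^+)}=1$, $x\in B_{1/4}^+$ and $s=\min\{\dist(x,\Gamma_w),1/16\}$. In $B_s(x)\cap B_1^+$ we have $|w|\leq Cs^{3/2}$, and $w$ satisfies a pure Dirichlet or a pure conormal condition on the flat boundary. Schauder estimates give $|\nabla w|\leq Cs^{1/2}$ and $[\nabla w]_{C^{0,\alpha}}\leq Cs^{1/2-\alpha}$ in $B_{s/2}(x)\cap B_1^+$. The second bound controls pairs of points which lie in such a ball, and the first controls all other pairs.
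\end{proof}

\subsection{Sharpness}

Let $\mu$ be a concave modulus of continuity with $0<\mu\leq1/2$ on $(0,1]$, and put $\Theta(r)=\int_r^1\mu(t)\frac{dt}t$. By concavity, if $N$ is smooth on the unit sphere, then $\mu(|x|)N(x/|x|)$ has modulus of continuity $C\mu$. Hence so do the metrics below. If $\mu$ violates the Dini condition, then $\Theta(r)\to\infty$ as $r\to0$. Applied to a small multiple of the given modulus, the two examples therefore prove Theorem \ref{thm:dini} (ii).

\begin{example}[Spirals]\label{ex:spiral}
Let $J$ generate the rotations of the $(x_{n-1},x_n)$-plane, and put $\Psi(x)=\exp(\Theta(|x|)J)x$. This map is bi-Lipschitz and preserves volume, spheres about $0$ and the upper half-space. With $\hat x=x/|x|$ and $N=J\hat x\otimes\hat x$ we have $N^2=0$, and $w=w_{3/2}\circ\Psi$ is a solution for
\[
A=D\Psi^{-1}D\Psi^{-t}=(I+\mu(|x|)N)(I+\mu(|x|)N)^t.
\]
The origin has vanishing order $3/2$. The free boundary meets $\p B_r'$ in the equator with normal $\exp(-\Theta(r)J)e_n$. So it has no tangent plane at $0$ if $\Theta$ is unbounded.

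If $\mu(r)=1/\ln(1/r)$ near $0$, then $|\nabla A|\leq C\mu(|x|)/|x|$ there, and $A\in W^{1,n+1}$. If we take for $\mu$ a positive constant instead, then $A\in W^{1,p}$ for all $p<n+1$. In this case dilations map $\Lambda_w$ to rotated copies of itself, and $\beta(0,r)$ is a positive constant.
\end{example}

\begin{example}[Loss of growth]
Write $x_n+ix_{n+1}=s\exp(i\phi)$. Let $A$ be diagonal in the corresponding cylindrical frame, with entry $(1-\mu(s))^{-1}$ in the radial direction, $1-\mu(s)$ in the angular direction and $1$ in the $x''$ directions. Put
\[
w=\exp\big(\tfrac32\Theta(s)\big)s^{3/2}\cos\tfrac{3\phi}2.
\]
Since $s\p_sw=\frac32(1-\mu)w$, we have
\[
\frac1s\p_s\Big(\frac{s\,\p_sw}{1-\mu}\Big)+\frac{1-\mu}{s^2}\p_\phi^2w=0.
\]
The Signorini conditions hold at $\phi=0$ and $\phi=\pi$, as they do for $w_{3/2}$. So $w$ is a solution, and it violates \eqref{eq:growth} if $\Theta$ is unbounded.
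\end{example}

\section{Perturbations: Non-flat Obstacles}\label{sec:pert}

\begin{proof}[Proof of Theorem \ref{thm:obst}]
Put $\sigma=\alpha-1/2$. The statement is local, so we may shrink the domain.

\emph{Step 1: Reduction to \eqref{eq:viF}.} Let $k=-\sum_{j\leq n}a^{n+1,j}\p_j\varphi/a^{n+1,n+1}\in C^{0,\alpha}(B_1')$, and let $k_t$ be its mollification at scale $t$. The function $\psi(x)=\varphi(x')+x_{n+1}k_{x_{n+1}}(x')$ is $C^{1,\alpha}$. On $B_1'$ it satisfies $\psi=\varphi$ and $A\nabla\psi\cdot e=0$. Hence $u=w-\psi$ solves \eqref{eq:viF} with $F=A\nabla\psi\in C^{0,1/2+\sigma}$, and $\Lambda_u$ is the contact set of $w$. As $\psi-L_x=O(|\cdot-x|^{1+\alpha})$, a point is regular exactly if $u$ has vanishing order less than $3/2+\sigma$ there.

\emph{Step 2: Regularity.} Near such a point we use Propositions \ref{prop:open} and \ref{prop:iter} with $\gamma\in(\sigma,1)$. By (d), the numbers $\delta_k$ decay geometrically. So $\sum\epsilon_k<\infty$, and (b) gives $a_k\sim a_0$, uniformly in the center. This improves the decay to $\delta_k\leq Cr_k^\sigma$, and hence $\E_k\leq Cr_k^\sigma$. Now \eqref{eq:discrete} gives $\beta(x,r)\leq Cr^\sigma$, and Lemma \ref{lem:geom} (b) shows that the free boundary is $C^{1,\sigma}$.

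\emph{Step 3: The converse.} Let $\Lambda$ be a $C^{1,\sigma}$ subgraph. Take $w$, $X$ and $E$ from the proof of Proposition \ref{prop:construct} (a). Here $b\leq Cd^\sigma$, so by \eqref{eq:E} the field $E$ is $C^{0,\alpha}$ and vanishes on $\Gamma$. Let $\psi\in H^1(B_R^+)$ solve
\[
\int_{B_R^+}\nabla\psi\cdot\nabla\phi=\int_{B_R^+}E\cdot\nabla\phi\quad\text{for all }\phi\in H^1(B_R^+).
\]
By Schauder theory, $\psi\in C^{1,\alpha}(B_{R/2}^+)$ and $\p_{n+1}\psi=E\cdot e$ on $B_{R/2}'$. The function $\tilde w=w+\psi$ satisfies $\int\nabla\tilde w\cdot\nabla\phi=\int X\cdot\nabla\phi$. So it solves the problem for $A=I$ with the obstacle $\varphi=\psi|_{\R^n}$, and its contact set is $\Lambda$. At $x\in\Gamma$ we have $\p_{n+1}\psi(x)=0$, and therefore $\tilde w-L_x=w+O(|\cdot-x|^{1+\alpha})$. This function vanishes to order $3/2$, so $x$ is regular.
\end{proof}

\end{document}
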